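\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumptions}[theorem]{List}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}

\title{A Brownian particle in a thermal wave field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the translation-invariant Hamiltonian model of Bruneau and De Bi\`evre, in which a classical particle in $\R^d$ is coupled to a continuum of vibrating membranes, and we give the membranes a positive temperature. We prove that the position of the particle converges under diffusive scaling to a nondegenerate Brownian motion whose covariance is given by the Green--Kubo formula. The dimension, mass, coupling strength, wave speed and temperature are arbitrary and are held fixed. We also prove return to equilibrium, and show that the velocity autocorrelation decays faster than any power. The proof cuts the trajectory into independent life cycles. The atom that separates the cycles is constructed at high speed, where averaging nearly decouples the particle from the field.
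\end{abstract}

\section{Introduction}

Brownian motion is expected to describe, on large scales, a mechanical particle immersed in a medium at positive temperature. In a microscopic model the particle and the medium evolve together by Hamilton's equations, and only the initial state is random. The particle disturbs the medium and later feels that disturbance. A derivation of Brownian motion has to show that this memory is lost.

Apart from chaotic billiards~\cite{BS}, the standard derivations rely on an explicit solution or on a small parameter. A particle coupled linearly to harmonic oscillators obeys a linear equation, which can be solved~\cite{FKM}. A particle in an ideal gas follows an Ornstein--Uhlenbeck process in the limit of large mass~\cite{Holley,DGL}. For quantum particles on a lattice, diffusion was proved at small coupling in~\cite{DFP,DK}. For a classical particle coupled nonlinearly to a wave field, Jak\v si\'c and Pillet proved return to equilibrium when the particle is confined by an external potential~\cite{JP}.

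Bruneau and De Bi\`evre~\cite{BdB} introduced a Hamiltonian model for friction in a homogeneous medium, with an independent wave field attached to every point of space. They worked at zero temperature and large wave speed. They showed that the particle comes to rest or, under a small constant force, approaches a limiting velocity. Mean-field versions were studied in~\cite{DGV}. At positive temperature, normal transport in closely related oscillator media has been supported by simulations and approximate kinetic descriptions~\cite{LPD,DP}. To the best of our knowledge, it has remained open whether the particle of~\cite{BdB} diffuses at positive temperature, even at small fixed coupling.

This article proves that it does, for all values of the parameters. The method comes from the work of Clark and Dubois~\cite{CD} on a linear Boltzmann particle in a periodic potential. They combine the time-averaging of the force on a fast particle with a decomposition of the trajectory into life cycles by Nummelin splitting. In their model the collisions supply the minorization needed for the splitting. In the present model there are no collisions, and we obtain the minorization from the averaging itself.

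\subsection{Model and results}

The particle has mass $m$, position $q\in\R^d$ and momentum $p$. The field $\psi(x,\mathbf y)$, with $x\in\R^d$ and $\mathbf y\in\R^3$, has conjugate momentum $\pi$ and wave speed $c_0>0$. The Hamiltonian of~\cite{BdB} is
\begin{equation}\label{Ham}
\frac{|p|^2}{2m}+\frac12\iint\big(\pi^2+c_0^2|\nabla_{\mathbf y}\psi|^2\big)\,dx\,d\mathbf y+\iint\rho(x-q)\rho_2(\mathbf y)\psi(x,\mathbf y)\,dx\,d\mathbf y .
\end{equation}

\begin{assumptions}\label{Assump}\text{ }
\begin{enumerate}
\item The function $\rho\in C_c^\infty(\R^d)$ has nonzero integral.
\item The function $\rho_2\in C_c^\infty(\R^3)$ is radial and has nonzero integral.
\end{enumerate}
\end{assumptions}

Only the radial part of $\psi$ interacts with the particle. As recalled in Sect.~\ref{SecRed}, this part is equivalent to a field $\eta(x,s)$, $s\in\R$, with energy $\frac12\iint\eta^2$, and the equations of motion become
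\begin{equation}\label{Transport}
(\partial_t+\partial_s)\eta=-\rho(x-q)g'(s),\qquad m\ddot q=-\nabla_q\iint\rho(x-q)g(s)\eta(x,s)\,dx\,ds .
\end{equation}
Here $g\in C_c^\infty(\R)$ and $\int g\neq0$. A free thermal field at inverse temperature $\beta$ is $\beta^{-1/2}$ times a white noise. We shift $s$ and choose the units of time, length and mass so that $m=\beta=1$ and $g$ is supported in $[0,1]$. The amplitude and range of $\rho$ remain arbitrary.

Label the field by the time $\tau=t-s$ at which it enters the interaction region. In $\cH=L^2(\R^d\times\R)$ define
$$\Phi_{x,t}(x',\tau)=\rho(x'-x)g(t-\tau),\qquad \Psi_{x,t}=\partial_t\Phi_{x,t}.$$
Both functions are supported in $t-1\le\tau\le t$. A field $v$ produces the potential $\cA v(x,t)=\langle\Phi_{x,t},v\rangle$. The kernel $\Gamma(x,t)=\langle\Phi_{x,t},\Psi_{0,0}\rangle$ is smooth and compactly supported. In the variables $(x,\tau)$, the first equation in~\eqref{Transport} says that
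\begin{equation}\label{Duhamel}
\eta_t=\eta_0-\int_0^t\Psi_{q(r),r}\,dr .
\end{equation}

Let $\xi$ be a white noise on $\R^d\times\R$. We always assume that the incoming part of the initial field is thermal, that is, $\eta_0=\xi$ for $\tau>0$. The rest of the initial field acts only through $U_0=\cA(1_{\tau\le0}\eta_0)$. With $\Xi_t=\cA(1_{0<\tau\le t}\,\xi)$, the dynamics takes the form
\begin{equation}\label{Dyn}
\begin{gathered}
U_t(x,s)=U_0(x,t+s)+\Xi_t(x,t+s)-\int_0^t\Gamma\big(x-q(r),t+s-r\big)\,dr,\qquad s\ge0,\\
\dot q(t)=p(t),\qquad \dot p(t)=-\nabla U_t\big(q(t),0\big).
\end{gathered}
\end{equation}
Gradients always refer to the position variable. For a function $U$ on $\R^d\times[0,\infty)$, put
$$|U|_R=\sup_{|x|\le R,\ s\ge0}\ \max_{0\le j\le3}|\nabla^jU(x,s)|.$$
Let $\mathcal U$ consist of the functions $U$ that satisfy $|U|_R=o(R)$ and belong to the closure of
$$\{\cA v:\ v\in\cH,\ v=0\text{ for }\tau>0\}$$
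in $C^\infty(\R^d\times[0,\infty))$. Such functions vanish for $s\ge1$. We give $\mathcal U$ the topology of locally uniform convergence of all derivatives.

For $U_0\in\mathcal U$, equation~\eqref{Dyn} has a unique global solution, because the force is locally Lipschitz and grows at most linearly. The process $Z_t=(q(t),p(t),U_t)$ is Markovian. By translation invariance, so is the state seen from the particle,
$$Y_t=\big(p(t),\,U_t(q(t)+\cdot\,)\big)\in\Sigma:=\R^d\times\mathcal U .$$
Completing the square in the energy identifies the Gibbs state. It is the Gaussian measure $\mu$ on $\Sigma$ under which $p$ is standard normal and independent of $U=\cA(1_{\tau\le0}\xi-\Phi_{0,0})$. Its invariance is verified in Sect.~\ref{SecInv}.

We write $\Prob_y$ for the law of the process with $q(0)=0$ and $Y_0=y$, and $\Prob_\mu$ for the stationary law. Let $\alpha(t)$ be the supremum of $|\mathrm{Cov}_\mu(F,G)|$ over all $F,G$ bounded by one such that $F$ depends on $(Y_r)_{r\le r_1}$ and $G$ on $(Y_r)_{r\ge r_1+t}$, for some $r_1$. Let $\mathbf C(t)=\E_\mu[p(0)\otimes p(t)]$. The main results are the following.

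\begin{theorem}\label{ThmMix}\text{ }
\begin{enumerate}
\item There are $c,C>0$ such that $\alpha(t)+|\mathbf C(t)|\le Ce^{-c\log^2t}$ for all $t\ge1$.
\item For every $y\in\Sigma$, the law of $Y_t$ under $\Prob_y$ converges to $\mu$ in total variation.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{ThmMain}
The Green--Kubo matrix
$$\mathbf D=\frac12\int_0^\infty\big(\mathbf C(t)+\mathbf C(t)^{\mathsf T}\big)\,dt$$
is positive definite. For every $y\in\Sigma$, the process $\varepsilon q(t/\varepsilon^2)$ under $\Prob_y$ converges in law as $\varepsilon\searrow0$ to a centered Brownian motion with covariance $2\mathbf Dt$. The convergence is for the uniform metric on bounded time intervals. Moreover, $t^{-1}\E_\mu[q(t)\otimes q(t)]\to2\mathbf D$.
\end{theorem}

Integration over $y$ extends the convergence to any random initial state that is independent of the incoming field. This covers thermal equilibrium. It also covers a particle placed with a prescribed momentum into a free thermal field.

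\subsection{Further discussion}

\subsubsection{Features of the model}

The force in~\eqref{Dyn} is a smooth Gaussian field evaluated along the trajectory, plus a nonlinear memory term. Since the force is infinitely differentiable in time, a change of drift cannot in general be removed by Girsanov's theorem. The state space is infinite dimensional, and the equilibrium measure has infinitely many mutually singular translates. It is therefore not evident that the transition laws from two different states have any part in common.

The proof uses the finite duration of the interaction, which reflects Huygens' principle in the membranes. We do not treat media with infinite memory or the response to an external force. The rate in Thm.~\ref{ThmMix} is not claimed to be sharp.

\subsubsection{Rough picture of the behavior at high speed}

A particle with speed $\ell\gg1$ crosses about $\ell$ independent patches of the field per unit time. The integrated random force is then of order $\ell^{-1/2}$. The particle also leaves its own wake within a time of order $\ell^{-1}$. Hence the friction becomes weak at high speed, and fast particles relax slowly.

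The same effect makes a fast particle easy to control. Its linearized equation of motion is a small perturbation of $\ddot w=0$. A small change in the initial state can thus be cancelled \emph{exactly} by a small change in the incoming field. One part of this change corrects the position and momentum, and a second part erases the difference between the two wakes.

\subsubsection{Techniques and strategy of the proof}

We take two ideas from~\cite{CD}. The first is to estimate the time integral of a force along a fast trajectory, which is much smaller than the force itself. The second is to create an atom by the splitting technique of~\cite{Nummelin,AN}, and to write an integral functional as a sum over life cycles plus boundary terms. The atom in~\cite{CD} lies at low energy, whereas ours lies at high speed.

The exact cancellation is converted into a total variation estimate by Gaussian integration by parts, in the manner of~\cite{Bismut,HM}. The passage from this estimate to a minorization is a variant of the classical construction of small sets~\cite[Ch.~5]{MT}. To bound the duration of a life cycle, we combine the overlap of nearby transition laws with Gaussian isoperimetry. This is the conductance method of~\cite{LS}; see also~\cite{ALPW}. It gives a weak Poincar\'e inequality in the sense of~\cite{RW}. States of size $R$ have Gibbs probability at most $e^{-cR^2}$, so we can afford losses of order $e^{CR}$ in all the dynamical estimates.

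\subsubsection{Conventions and organization of the article}

The constants $c,C>0$ depend only on $d,\rho,g$ and may change between lines. The transition kernels of $Z_t$ and $Y_t$ are $\hat P_t$ and $P_t$. We identify $y=(p,U)$ with $z=(0,p,U)$. For a signed measure, $\|\kappa\|=\sup_{|u|\le1}|\kappa(u)|$. The \emph{overlap} of two measures is the mass of their minimum.

We use three standard Gaussian facts~\cite{Bogachev}. First, Sobolev's inequality and Gaussian concentration on unit cubes give, for $X=\Xi_3$ and for $X=\cA(1_{\tau\le0}\xi)$,
\begin{equation}\label{Tail}
\Prob\big[|X|_R>u\big]\le CR^de^{-cu^2},\qquad R\ge1,\ u>0 .
\end{equation}
Second, the support of a centered Gaussian measure is the closure of its Cameron--Martin space. Hence $\mu$ charges every nonempty open subset of $\Sigma$. Third, let
$$K=\{(p,\cA v):\ |p|^2+\|v\|^2\le1,\ v=0\text{ for }\tau>0\}$$
be the Cameron--Martin unit ball of $\mu$, and let $\mathsf N$ be the standard normal distribution function. Borell's inequality states that
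\begin{equation}\label{Borell}
\mu(A+\delta K)\ge\mathsf N\big(\mathsf N^{-1}(\mu(A))+\delta\big).
\end{equation}

The remaining sections are arranged as follows.
\begin{itemize}
\item Section~\ref{SecSplit} states two dynamical estimates and uses them to construct the life cycles.
\item Section~\ref{SecReturns} proves mixing and bounds the duration of a life cycle.
\item Section~\ref{SecFast} contains the averaging argument behind the first dynamical estimate.
\item Section~\ref{SecBrown} completes the proofs of the theorems.
\item Section~\ref{SecMisc} collects the deferred proofs.
\end{itemize}

\section{Nummelin splitting at high speed}\label{SecSplit}

\begin{convention}
Let $L$ be a large constant, to be fixed in Sect.~\ref{SecFast}. A state $z=(q,p,U)$ is \emph{fast} if
$$\ell:=|p|>L\qquad\text{and}\qquad|U(q+\cdot\,)|_{10\ell}<\log\ell .$$
For such a state and $z'=(q',p',U')$, put
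$$d_z(z')=|q-q'|+|p-p'|+|(U-U')(q+\cdot\,)|_{10\ell}.$$
A state $y=(p,U)\in\Sigma$ is \emph{$R$-regular} if $|p|\le R$ and $|U|_{3R}\le R$.
\end{convention}

Every state is $R$-regular for all large $R$. By~\eqref{Tail}, the states that are not $R$-regular have $\mu$-measure at most $Ce^{-cR^2}$.

The next proposition is the central estimate and is proved in Sect.~\ref{SecFast}. The lemma after it is proved in Sect.~\ref{SecReachProof}.

\begin{proposition}\label{PropFast}
For each fast state $z$ with speed $\ell$, there is a kernel $T_z(z',\cdot)\le\hat P_3(z',\cdot)$, defined for $d_z(z')\le1$, that has total mass at least $\frac12$ and satisfies
$$\|T_z(z',\cdot)-T_z(z,\cdot)\|\le\ell^C d_z(z').$$
\end{proposition}

\begin{lemma}\label{LemReach}
There are $R_0,C$ such that the following statements hold for $R\ge R_0$ and every $R$-regular state $y=(p,U)$.
\begin{enumerate}
\item With $\Prob_y$-probability at least $1-R^{-1}$, the state $Y_3$ is fast or $\sqrt R$-regular.
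\item Let $y'=(p',U')$ satisfy $\epsilon:=|p-p'|+|U-U'|_{3R}\le e^{-CR}$. Let $Z,Z'$ start from $y,y'$ and be driven by the same noise. Then, with probability at least $e^{-CR}$,
$$Z_3\text{ is fast},\qquad|p(3)|\le4R,\qquad d_{Z_3}(Z_3')\le e^{CR}\epsilon .$$
\end{enumerate}
\end{lemma}

Our minorization includes the displacement of the particle. This will make the life cycles independent and will keep the diffusion matrix nondegenerate.

\begin{proposition}\label{PropAtom}
There are a nonempty open set $O\subset\Sigma$, a number $\lambda\in(0,1)$ and a probability measure $\nu$ on $\R^d\times\Sigma$ such that
\begin{equation}\label{Minor}
\Prob_y\big[(q(9),Y_9)\in\cdot\,\big]\ge\lambda\nu,\qquad y\in O.
\end{equation}
Moreover, $\nu$ is the law of a pair $(\Delta+b,Y)$ in which $b$ is uniform on a ball and independent of $(\Delta,Y)$.
\end{proposition}

\begin{proof}
Fix a fast state $z_0=(0,p_0,0)$. Put $S(z,\cdot)=T_{z_0}(z,\cdot)\hat P_3$ and $\kappa=S(z_0,\cdot)$. Part (2) of Lem.~\ref{LemReach}, with $y'=y$, shows that $\kappa$ charges the set of fast states. By separability, there is a fast state $z_*$ all of whose neighborhoods have positive $\kappa$-measure.

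Let $\varpi=T_{z_*}(z_*,\cdot)$. By Prop.~\ref{PropFast}, we can choose a neighborhood $B$ of $z_*$ on which $\|T_{z_*}(z',\cdot)-\varpi\|\le\frac1{16}$. Let $k(z',z'')$ be a jointly measurable density of the part of $T_{z_*}(z',\cdot)$ that is absolutely continuous with respect to $\varpi$. For $z'\in B$ we have $\varpi\{k(z',\cdot)<\frac12\}\le\frac18$. By Fubini's theorem and Markov's inequality, the set
$$G=\Big\{z'':\ \kappa\big(B\cap\{k(\cdot,z'')\ge\tfrac12\}\big)\ge\tfrac12\kappa(B)\Big\}$$
satisfies $\varpi(G^c)\le\frac14$. Hence $\varpi(G)\ge\frac14$.

On a neighborhood $O'$ of $z_0$ we have $\|S(z,\cdot)-\kappa\|\le\frac14\kappa(B)$, again by Prop.~\ref{PropFast}. For $z\in O'$ it follows that
$$\hat P_9(z,dz'')\ge\Big(\int_BS(z,dz')k(z',z'')\Big)\varpi(dz'')\ge\frac{\kappa(B)}{8}1_G(z'')\varpi(dz'').$$
The measure on the right is nonzero and does not depend on $z$.

Translations of the whole system act continuously on states. We can thus choose a neighborhood $O$ of $(p_0,0)$ in $\Sigma$ and $r>0$ such that the translate of any $y\in O$ by any $|b|\le r$ lies in $O'$. Translating back shifts $q(9)$ by $-b$ and does not change $Y_9$. Averaging the resulting lower bounds over $|b|\le r$ proves the proposition.
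\end{proof}

We now split the process. Let $\Delta_n=q(9n+9)-q(9n)$. For $y\in O$, let $\mathbf r(y;\cdot)\in[0,1]$ be a jointly measurable density of $\lambda\nu$ with respect to the left side of~\eqref{Minor}. Put $\mathbf r(y;\cdot)=0$ for $y\notin O$. Given the trajectory, toss independent coins $\zeta_n\in\{0,1\}$ with success probabilities $\mathbf r(Y_{9n};\Delta_n,Y_{9n+9})$. If $\mathcal G_n$ is generated by the trajectory up to time $9n$ and the earlier coins, then
\begin{equation}\label{Regen}
\Prob\big[\zeta_n=1,\ (\Delta_n,Y_{9n+9})\in\cdot\,\big|\,\mathcal G_n\big]=\lambda1_O(Y_{9n})\,\nu .
\end{equation}
Let $\sigma_1<\sigma_2<\cdots$ be the indices of the successes. The $k$th \emph{life cycle} is the interval $[9\sigma_k,9\sigma_{k+1})$. Define
$$N_k=\sigma_{k+1}-\sigma_k,\qquad X_k=\sum_{\sigma_k\le n<\sigma_{k+1}}\Delta_n,\qquad X_k^*=\sum_{\sigma_k\le n<\sigma_{k+1}}|\Delta_n| .$$
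We will see in Prop.~\ref{PropCycles} that every $\sigma_k$ is finite. By~\eqref{Regen} and the Markov property, the triples $(N_k,X_k,X_k^*)$ are then i.i.d., with a law that does not depend on the initial state. The state at time $9\sigma_1+9$ is independent of $\sigma_1$, and its law is the second marginal $\nu'$ of $\nu$. Integrating~\eqref{Minor} against $\mu$ gives
\begin{equation}\label{Dominated}
\nu'\le\frac{\mu}{\lambda\mu(O)} .
\end{equation}

\section{The frequency of returns to the atom}\label{SecReturns}

\subsection{Mixing in equilibrium}

Put $P=P_6$, and let $P^*$ be a Markov kernel representing its adjoint in $L^2(\mu)$. The kernel $Q=PP^*$ is reversible, and its Dirichlet form is
$$\mathcal E(u)=\frac12\iint|u(y)-u(y')|^2\mu(dy)Q(y,dy')=\|u\|_2^2-\|P^*u\|_2^2 .$$

\begin{lemma}\label{LemPoinc}
For all sufficiently large $R$, the following statements hold.
\begin{enumerate}
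\item If $y$ is $R$-regular and $y'-y\in e^{-CR}K$, then $Q(y,\cdot)$ and $Q(y',\cdot)$ have overlap at least $e^{-CR}$.
\item If $|u|\le1$, then $\mathrm{Var}_\mu(u)\le e^{CR}\mathcal E(u)+e^{-cR^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent Part (1): Every derivative of $\cA v$ is bounded by a constant times $\|v\|$. Thus Part (2) of Lem.~\ref{LemReach} applies to $y,y'$. After enlarging $C$, we find that with probability at least $e^{-CR}$ the state $Z_3$ is fast and $d_{Z_3}(Z'_3)$ is so small that the bound in Prop.~\ref{PropFast} is at most $\frac14$. On this event, $\hat P_3(Z_3,\cdot)$ and $\hat P_3(Z'_3,\cdot)$ have overlap at least $\frac14$. The overlap of two mixtures is at least the average of the overlaps. It also cannot decrease when we pass from $Z_6$ to $Y_6$ or apply $P^*$. This proves the claim.

\medskip\noindent Part (2): Let $\delta=e^{-CR}$ with the constant of Part (1), and let $\epsilon$ be the measure of the states that are not $R$-regular. For a set $A$ with $\mu(A)\le\frac12$, put $\mathbf q(A)=\int_AQ(y,A^c)\mu(dy)$. Define
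\begin{align*}
A_1&=\{y\in A:\ y\text{ is $R$-regular},\ Q(y,A^c)<\delta/2\},\\
A_2&=\{y\in A^c:\ y\text{ is $R$-regular},\ Q(y,A)<\delta/2\}.
\end{align*}
By reversibility and Markov's inequality, both $\mu(A\setminus A_1)$ and $\mu(A^c\setminus A_2)$ are at most
$$\vartheta:=2\mathbf q(A)/\delta+\epsilon .$$
The transition laws from a point of $A_1$ and a point of $A_2$ have overlap less than $\delta$. By Part (1), the set $A_1+\delta K$ is therefore disjoint from $A_2$. Since $(\log\mathsf N)'$ is bounded below on $(-\infty,1]$, inequality~\eqref{Borell} gives
$$2\vartheta\ge1-\mu(A_1)-\mu(A_2)\ge c\delta\mu(A_1)\ge c\delta\big(\mu(A)-\vartheta\big).$$
Consequently,
\begin{equation}\label{Cond}
\mu(A)\le\Lambda\,\mathbf q(A)+\epsilon',\qquad \Lambda=e^{CR},\quad\epsilon'=e^{-cR^2}.
\end{equation}

Suppose that $0\le f\le2$ and $\mu(f>0)\le\frac12$. Apply~\eqref{Cond} to the level sets of $f^2$, and then use the Cauchy--Schwarz inequality:
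$$\|f\|_2^2\le\frac\Lambda2\iint|f^2(y)-f^2(y')|\mu(dy)Q(y,dy')+4\epsilon'\le\Lambda\sqrt{2\mathcal E(f)}\,\|f\|_2+4\epsilon'.$$
Thus $\|f\|_2^2\le2\Lambda^2\mathcal E(f)+8\epsilon'$. Take for $f$ the positive and negative parts of $u$ minus its median. Their Dirichlet forms sum to at most $\mathcal E(u)$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Part (1) of Thm.~\ref{ThmMix}]
For $|u|\le1$, let $a_n=\mathrm{Var}_\mu(P^{*n}u)$. Lemma~\ref{LemPoinc} gives
$$a_n\le e^{CR}(a_n-a_{n+1})+e^{-cR^2},$$
and hence $a_n\le\exp(-ne^{-CR})+e^{-cR^2}$. With $R=(\log n)/(2C)$ we obtain
\begin{equation}\label{Decay}
\sup_{|u|\le1}\mathrm{Var}_\mu(P^{*n}u)\le Ce^{-c\log^2n}.
\end{equation}
By the Markov property, $\alpha(t)$ is bounded by the square root of the left side for $n=\lfloor t/6\rfloor$. Truncating the Gaussian vectors $p(0)$ and $p(t)$ at the level $\log t$ gives the bound on $\mathbf C(t)$.
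\end{proof}

\subsection{Existence and duration of the life cycles}

\begin{proposition}\label{PropCycles}\text{ }
\begin{enumerate}
\item For every $y\in\Sigma$, there are $\Prob_y$-almost surely infinitely many successes.
\item The variable $N_1$ has moments of all orders, and $\E[(X_1^*)^2]<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent Part (1): Let $\mathcal I$ be the event that, for each $j\in\{0,\dots,8\}$, we have $Y_{9n+j}\in O$ for infinitely many $n$. Put $f(y)=\Prob_y[\mathcal I]$. The event is invariant under the unit time shift, so $P_1f=f$. Mixing and $\mu(O)>0$ imply that $f=1$ almost everywhere for $\mu$.

Let $y$ be fast. Since $\mu$ has full support, there are $y_k\to y$ with $f(y_k)=1$. Then $f=1$ almost surely under $P_3(y_k,\cdot)$. Regarding $f$ as a translation-invariant function of $z$, we get from Prop.~\ref{PropFast} that
$$f(y)\ge\int f\,dT_y(y,\cdot)=\lim_k\int f\,dT_y(y_k,\cdot)\ge\frac12 .$$

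An arbitrary state is $R_0^{2^k}$-regular for some $k$. Apply Part (1) of Lem.~\ref{LemReach} repeatedly. With probability at least $\prod_{j\ge1}(1-R_0^{-2^j})>0$, the process reaches a state that is fast or $R_0$-regular. From an $R_0$-regular state it reaches a fast state with probability at least $e^{-CR_0}$. Hence $\inf f>0$.

The martingale $f(Y_n)$ converges almost surely to $1_{\mathcal I}$, so $\Prob_y[\mathcal I]=1$ for every $y$. The claim now follows from~\eqref{Regen} and the conditional Borel--Cantelli lemma.

\medskip\noindent Part (2): We can realize $\zeta_n$ as a function of $(Y_t)_{9n\le t\le9n+9}$ and an independent uniform variable. Under $\Prob_\mu$ its success probability is $\lambda\mu(O)>0$. Let $j=\lfloor\sqrt n\rfloor$. Keeping only the coins with indices $j,2j,\dots,j^2$ gives
$$\Prob_\mu[\zeta_1=\cdots=\zeta_n=0]\le(1-\lambda\mu(O))^j+j\,\alpha(9j-9).$$
The right side decays faster than every power of $n$. We can compute the law of a life cycle under $\Prob_\mu[\,\cdot\mid\zeta_0=1]$, which is bounded by a multiple of $\Prob_\mu$. Thus $N_1$ has all moments. Stationarity gives $\E_\mu(\int_0^{9n}|p(t)|dt)^4\le Cn^4$, and so
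$$\E[(X_1^*)^2]\le C\sum_{n\ge1}n^2\,\Prob[N_1=n]^{1/2}<\infty .\qedhere$$
\end{proof}

\section{Bounding force integrals along a fast trajectory}\label{SecFast}

In this section we prove Prop.~\ref{PropFast}. By translation invariance we may take $z=(0,p,U)$. We put $\ell=|p|$ and increase the lower bound $L$ on $\ell$ whenever necessary.

\subsection{Averaging of the force}

Let $\mathbb B$ be the Banach space of functions on $\{|x|\le10\ell\}\times[0,4]$ that are continuous together with their spatial derivatives up to order three, with the norm $|\cdot|_{10\ell}$. For $X\in\mathbb B$, define the correctors
$$I_j(a,t)=\int_0^t\nabla^jX(pr+a,r)\,dr$$
and the norm
$$\mathcal N(X)=\max\Big\{\frac{|X|_{10\ell}}{\log\ell},\ \ \ell^{1/8}\max_{j=2,3}\ \sup_{|a|\le\log^2\ell,\ t\le3}|I_j(a,t)|\Big\}.$$
For an initial state $\tilde z=(\tilde q,\tilde p,\tilde U)$ with $d_z(\tilde z)\le1$, let $q(t)$, $t\le3$, be the solution of~\eqref{Dyn} with $X$ in place of $\Xi_3$:
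\begin{equation}\label{Newton}
\ddot q(t)=-\nabla(\tilde U+X)(q(t),t)+\int_0^t\nabla\Gamma\big(q(t)-q(r),t-r\big)\,dr .
\end{equation}

\begin{lemma}\label{LemAver}\text{ }
\begin{enumerate}
\item We have $\Prob[\mathcal N(\Xi_3)\le1]\ge\frac12$.
\item If $\mathcal N(X)\le3$, then for $r,t\in[0,3]$,
\begin{equation}\label{Straight}
|q(t)|\le4\ell,\qquad|q(t)-q(r)|\ge\frac\ell2|t-r|,\qquad\Big|\int_0^t\nabla^2X(q(r),r)\,dr\Big|\le C\ell^{-1/8}\log\ell .
\end{equation}
On the set $\{\mathcal N\le3\}$, the map $X\mapsto q\in C^1[0,3]$ has Lipschitz constant at most $\ell^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent Part (1): The first term in $\mathcal N$ is controlled by~\eqref{Tail}. For the second term, note that $\Phi_{pr+a,r}$ and $\Phi_{pr'+a,r'}$ have disjoint supports unless $|r-r'|\le C/\ell$. For $X=\Xi_3$ and each fixed $j$, this gives
$$\E|I_j(a,t)|^2\le C\ell^{-1},\qquad\E|\partial_tI_j(a,t)|^2\le C.$$
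Since $I_j(a,0)=0$,
$$\E\sup_{t\le3}|I_j(a,t)|^2\le2\int_0^3\E\big[|I_j|\,|\partial_tI_j|\big]dt\le C\ell^{-1/2}.$$
We have $\nabla_aI_j=I_{j+1}$. Sobolev's inequality in $a$ therefore bounds the second moment of the supremum over $a$ and $t$ by $C\ell^{-1/2}\log^{2d}\ell$. Chebyshev's inequality gives the claim.

\medskip\noindent Part (2): While $|q|\le10\ell$, the acceleration in~\eqref{Newton} is at most $C\log\ell$. Hence $a(t)=q(t)-pt$ satisfies $|a|+|\dot a|\le C\log\ell$ on $[0,3]$. This gives the first two bounds. The third follows from the identity
$$\int_0^t\nabla^2X(q(r),r)\,dr=I_2(a(t),t)-\int_0^tI_3(a(r),r)\dot a(r)\,dr .$$
Finally, the force has Lipschitz constant at most $C\log\ell$, so Gronwall's inequality gives the last assertion.
\end{proof}

\subsection{Cancelling a change of the initial state}

Fix $z'$ with $\epsilon:=d_z(z')\le1$, and write $z'-z=(\delta q,\delta p,\delta U)$. For $\theta\in[0,1]$, start the process from
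$$z_\theta=z+\theta(z'-z)=(q_\theta,p_\theta,U_\theta).$$
Suppose that we vary $\theta$ and at the same time move the noise in a direction $v\in\cH$ supported in $1<\tau\le3$. The resulting variation $w$ of the trajectory solves
\begin{equation}\label{Lin}
\begin{split}
\ddot w(t)={}&-\nabla^2(U_\theta+X)(q(t),t)w(t)-\nabla\delta U(q(t),t)-\nabla\cA v(q(t),t)\\
&+\int_0^t\nabla^2\Gamma\big(q(t)-q(r),t-r\big)\big(w(t)-w(r)\big)\,dr,
\end{split}
\end{equation}
with $w(0)=\delta q$ and $\dot w(0)=\delta p$. By~\eqref{Dyn}, the variation of $U_3(x,s)$ is
\begin{equation}\label{LinField}
\Big\langle\Phi_{x,3+s},\ v-\int_0^3w(r)\cdot\nabla\Psi_{q(r),r}\,dr\Big\rangle .
\end{equation}

\begin{lemma}\label{LemControl}
For $\mathcal N(X)\le3$, there is $v=v_\theta(X)\in\cH$, supported in $1<\tau\le3$, such that $w(3)=\dot w(3)=0$ and~\eqref{LinField} vanishes for all $x$ and all $s\ge0$. On $\{\mathcal N\le3\}$, both the supremum norm and the Lipschitz constant of $X\mapsto v_\theta(X)$ are at most $\ell^C\epsilon$.
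\end{lemma}

\begin{proof}
On $[0,1]$, equation~\eqref{Lin} does not involve $v$. Its solution $w_0$ there satisfies $\|w_0\|_{C^1}\le\ell^C\epsilon$ by Gronwall's inequality.

We look for $v$ in the form $v_1+v_2$, where
\begin{align*}
v_1(x,\tau)&=-\Big(\int\rho\Big)^{-1}\big(k(\tau)\cdot x\big)\,1_{|x|\le5\ell}\,1_{1<\tau\le2},\\
v_2&=1_{\tau>2}\int_0^3w(r)\cdot\nabla\Psi_{q(r),r}\,dr,
\end{align*}
and $k(\tau)=k_0+k_1\tau$ with $k_0,k_1\in\R^d$. For $s\ge0$, the function $\Phi_{x,3+s}$ is supported in $\tau\ge2$. Thus~\eqref{LinField} vanishes for this choice of $v$.

In the ball $|x|\le4\ell$, the field $v_1$ produces the spatially constant force
$$f_k(t)=\int_1^2g(t-\tau)k(\tau)\,d\tau .$$
With $\bar g=\int g\neq0$, we have
\begin{equation}\label{Moments}
\int_1^3f_k=\bar g\int_1^2k,\qquad\int_1^3(3-t)f_k(t)\,dt=\bar g\int_1^2(3-\tau)k(\tau)\,d\tau-\Big(\int sg(s)\,ds\Big)\int_1^2k .
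\end{equation}
The linear map from $(k_0,k_1)$ to these two integrals is invertible and does not depend on $\ell$.

For $t\ge1$, the functions $U_\theta$ and $\delta U$ vanish. Equation~\eqref{Lin} on $[1,3]$ is then equivalent to
\begin{equation}\label{Fixed}
\dot w(t)=\dot w_0(1)+\int_1^tf_k+(\mathcal Kw)(t),\qquad w=w_0\text{ on }[0,1].
\end{equation}
Here $\mathcal K:C^1[0,3]\to C[1,3]$ is linear, and $\mathcal Kw$ is the integral over $[1,t]$ of three terms. We bound them separately.
\begin{itemize}
\item The term $-\nabla^2X(q(r),r)w(r)$ contributes at most $C\ell^{-1/8}(\log\ell)\|w\|_{C^1}$. This follows from an integration by parts and the last bound in~\eqref{Straight}.
\item In the memory term of~\eqref{Lin}, the integrand vanishes unless $|q(t)-q(r)|\le C$. By~\eqref{Straight} this requires $|t-r|\le C/\ell$, so the contribution is at most $C\ell^{-1}\|w\|_\infty$.
\item The force due to $v_2$ is $-\int_0^3\langle\nabla\Phi_{q(t),t},1_{\tau>2}\,w(r)\cdot\nabla\Psi_{q(r),r}\rangle\,dr$. The same support argument bounds it by $C\ell^{-1}\|w\|_\infty$.
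\end{itemize}
Thus $\|\mathcal K\|\le C\ell^{-1/8}\log\ell$.

Replace $\mathcal Kw$ in~\eqref{Fixed} by a given continuous function $e$ with $e(1)=0$. By~\eqref{Moments}, there is a unique $k$ for which the solution satisfies $w(3)=\dot w(3)=0$. The pair $(k,w)$ depends linearly on $(w_0,e)$, and
$$|k_0|+|k_1|+\|w\|_{C^1}\le C\big(\|w_0\|_{C^1}+\|e\|_\infty\big).$$
For large $L$, the map $e\mapsto\mathcal Kw$ is therefore a contraction with constant at most $\frac12$. Its fixed point solves~\eqref{Fixed} together with the terminal conditions. Since~\eqref{Lin} has a unique solution for any given $v$, the function $w$ is indeed the variation produced by $v=v_1+v_2$. Moreover,
$$\|v\|\le C\ell^{1+d/2}(|k_0|+|k_1|)+C\|w\|_\infty\le\ell^C\epsilon .$$

It remains to check the dependence on $X$. The norm of $\mathbb B$ controls three spatial derivatives. By Lem.~\ref{LemAver}, the coefficients in~\eqref{Lin} and the operator $\mathcal K$ are thus Lipschitz in $X$ with constant $\ell^C$. The inhomogeneous term, and hence $w_0$, is Lipschitz with constant $\ell^C\epsilon$. The fixed point of a uniform contraction inherits this bound, and so does $v$.
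\end{proof}

\subsection{Proof of Prop.~\ref{PropFast}}

Let $\mathscr D$ be the Malliavin derivative with respect to $\xi$, and let $\mathscr D^*$ be its adjoint. We use the following standard fact~\cite[Prop.~1.3.1]{Nualart}. An $\cH$-valued variable $V\in\mathbb D^{1,2}$ lies in the domain of $\mathscr D^*$, and
\begin{equation}\label{Skor}
\E|\mathscr D^*V|^2\le\E\|V\|^2+\E\|\mathscr DV\|_{\mathrm{HS}}^2 .
\end{equation}

\begin{proof}[Proof of Prop.~\ref{PropFast}]
Let $\chi(X)=\min\{1,(2-\mathcal N(X))_+\}$, and define
$$T_z(z',A)=\E\big[\chi(\Xi_3)\,1_A(Z_3)\big],\qquad Z_0=z'.$$
This kernel is bounded by $\hat P_3$. Its mass is at least $\frac12$ by Lem.~\ref{LemAver}.

By Lem.~\ref{LemControl}, the map $\chi v_\theta:\mathbb B\to\cH$, extended by zero, has supremum norm and Lipschitz constant at most $\ell^C\epsilon$. Let $\mathcal W$ be the $L^2$-Sobolev space of order $d+4$ on $\{|x|\le10\ell\}\times[0,4]$. It embeds in $\mathbb B$ with a constant independent of $\ell$. The linear map $\cH\to\mathcal W$ that defines $\Xi_3$ is Hilbert--Schmidt, with squared norm
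$$\E\|\Xi_3\|_{\mathcal W}^2\le C\ell^d .$$
Put $V_\theta=(\chi v_\theta)(\Xi_3)$. By finite-dimensional approximation and the chain rule for Lipschitz maps, $V_\theta$ belongs to $\mathbb D^{1,2}$ and $\|\mathscr DV_\theta\|_{\mathrm{HS}}\le\ell^C\epsilon$. Inequality~\eqref{Skor} then gives
$$\E|\mathscr D^*V_\theta|\le\ell^C\epsilon .$$

Let $u$, with $|u|\le1$, be a smooth function with bounded derivatives of $q$, $p$ and finitely many values of $U$. For the process started at $z_\theta$, put
$$G_\theta=\min\{1,(3-\mathcal N(\Xi_3))_+\}\,u(Z_3).$$
This is a Lipschitz function of $\Xi_3\in\mathbb B$ and finitely many further Gaussian variables. It therefore belongs to $\mathbb D^{1,2}$.

On the open set $\{\mathcal N<2\}$ we have $G_\theta=u(Z_3)$. There Lem.~\ref{LemControl} says that
$$\partial_\theta G_\theta+\langle\mathscr DG_\theta,v_\theta\rangle=0.$$
Outside this set $\chi$ vanishes. Consequently,
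$$\Big|\frac{d}{d\theta}T_z(z_\theta,u)\Big|=\big|\E\langle\mathscr DG_\theta,V_\theta\rangle\big|=\big|\E[G_\theta\,\mathscr D^*V_\theta]\big|\le\ell^C\epsilon .$$
We integrate over $\theta\in[0,1]$. The functions $u$ considered here determine the total variation norm, so the proof is complete.
\end{proof}

\section{Convergence to Brownian motion}\label{SecBrown}

\begin{proof}[Proof of Part (2) of Thm.~\ref{ThmMix}]
The measure $\nu'$ has a bounded density by~\eqref{Dominated}. Thus~\eqref{Decay} shows that $\|\nu'P_t-\mu\|\to0$. Conditioning on $\sigma_1$ gives
$$\|P_t(y,\cdot)-\mu\|\le2\Prob_y\big[9\sigma_1+9>t/2\big]+\sup_{r\ge t/2}\|\nu'P_r-\mu\| .$$
The right side tends to zero by Prop.~\ref{PropCycles}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{ThmMain}]
Under $\Prob_\mu$, the ergodic theorem gives $q(t)/t\to0$. Comparison with the law of large numbers for the life cycles shows that $\E X_1=0$. Put
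$$\mathbf S=\frac{\E[X_1\otimes X_1]}{9\,\E N_1}.$$
The first step of a life cycle has law $\nu$, and the rest of the cycle depends on that step only through the new state. By Prop.~\ref{PropAtom}, the law of $X_1$ is therefore a convolution in which one factor is the uniform law on a ball. Hence $\mathbf S$ is positive definite.

Now start from any $y\in\Sigma$. Let $n(t)$ be the number of life cycles completed by time $t$. Then $n(t)/t\to(9\E N_1)^{-1}$ almost surely. Donsker's theorem and this time change show that
$$\varepsilon\sum_{k\le n(t/\varepsilon^2)}X_k$$
converges to a Brownian motion with covariance $\mathbf St$.

For $t\le T$, the difference between $q(t)$ and $\sum_{k\le n(t)}X_k$ is bounded by the sum of three boundary terms:
$$\int_0^{9\sigma_1+9}|p(r)|\,dr,\qquad\max_{k\le T+1}X_k^*,\qquad\max_{\sigma_1<n\le\sigma_1+T}\int_{9n}^{9n+9}|p(r)|\,dr .$$
The first is almost surely finite and does not depend on $T$. The second is $o(\sqrt T)$ in probability, because the $X_k^*$ are identically distributed and square integrable. For the third, use~\eqref{Dominated}, stationarity and a union bound. The probability that it exceeds $\delta\sqrt T$ is at most
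$$CT\,\Prob_\mu\Big[\int_0^9|p(r)|\,dr>\delta\sqrt T\Big],$$
which tends to zero. This proves the invariance principle with covariance $\mathbf St$.

It remains to identify $\mathbf S$. Since $\mathbf C$ is integrable, $t^{-1}\E_\mu[q(t)\otimes q(t)]\to2\mathbf D$. We use Yokoyama's moment bound~\cite[Thm.~1]{Yokoyama} in the following form. If a centered stationary sequence has a finite eighth moment and its strong mixing coefficients satisfy $\sum_n n\,\alpha(n)^{1/2}<\infty$, then its $n$th partial sum has fourth moment $O(n^2)$. By Thm.~\ref{ThmMix}, this applies to the components of $(\Delta_n)$. Thus $|q(9n)|^2/n$ is uniformly integrable under $\Prob_\mu$, and $\mathbf S=2\mathbf D$.
\end{proof}

\section{Miscellaneous proofs}\label{SecMisc}

\subsection{Reduction to the transport equation}\label{SecRed}

Let $\bar\psi(x,r)$ be the spherical mean of $\psi$ over $|\mathbf y|=r$. Extend $\varphi=\sqrt{4\pi}\,r\bar\psi$ and $\varsigma=\sqrt{4\pi}\,r\rho_2(r)$ to odd functions of $r\in\R$. Hamilton's equations for~\eqref{Ham} give
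$$\partial_t^2\varphi-c_0^2\partial_r^2\varphi=-\rho(x-q)\varsigma(r).$$
Define
$$\eta(x,s)=\sqrt{c_0/2}\,\big(c_0\partial_r\varphi-\partial_t\varphi\big)(x,c_0s),\qquad g(s)=\frac1{\sqrt{2c_0}}\int_{c_0s}^\infty\varsigma(r)\,dr .$$
Differentiation gives the first equation in~\eqref{Transport}. The functions $\partial_r\varphi$ and $g$ are even, while $\partial_t\varphi$ is odd. It follows that the energy of the radial part of the field is $\frac12\iint\eta^2$, and that
$$\int\rho_2\psi\,d\mathbf y=\int_0^\infty\varsigma\varphi\,dr=\int_\R g\eta\,ds .$$
This gives the second equation. The function $g$ has compact support because $\varsigma$ is odd and compactly supported. Finally, $\int g$ is a positive multiple of $\int\rho_2$.

\subsection{Invariance of the Gibbs state}\label{SecInv}

Put $\omega_t=\eta_t+\Phi_{q(t),t}$. By~\eqref{Duhamel} and $\langle\nabla\Phi_{q,t},\Phi_{q,t}\rangle=0$, the equations of motion are
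$$\dot q=p,\qquad\dot p=-\langle\nabla\Phi_{q,t},\omega\rangle,\qquad\dot\omega=p\cdot\nabla\Phi_{q,t},$$
and
\begin{equation}\label{FromOmega}
U_t(x,s)=\big\langle\Phi_{x,t+s},\,1_{\tau\le t}\,\omega_t-\Phi_{q(t),t}\big\rangle .
\end{equation}
Let $\mathbf m$ be the product of Lebesgue measure for $q$, the standard normal law for $p$, and white noise for $\omega$.

Take finite-rank orthogonal projections $\Pi_n$ increasing to the identity on $\cH$, and replace $\nabla\Phi$ by $\Pi_n\nabla\Phi$ in the equations of motion. The resulting flow fixes $(1-\Pi_n)\omega$. In the remaining finitely many coordinates it is divergence free and conserves $|p|^2+\|\Pi_n\omega\|^2$. It therefore preserves $\mathbf m$.

Along a subsequence, $\langle\Pi_n\Phi_{x,t},\omega_0\rangle$ converges almost surely to $\cA\omega_0$, locally uniformly with all derivatives. The deterministic memory kernels converge in the same sense. By continuous dependence on the coefficients, the approximate trajectories converge, as do the potentials defined from them by~\eqref{FromOmega}.

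Let $0\le f\le1$ be continuous on $\Sigma$, and let $\phi\in C_c(\R^d)$ be nonnegative with integral one. For the approximate flows, $\int\phi(q(t))f(Y_t)\,d\mathbf m=\mu(f)$. Fatou's lemma and the translation invariance of the limiting dynamics give
$$\E_\mu f(Y_t)=\int\phi(q(t))f(Y_t)\,d\mathbf m\le\mu(f).$$
The same inequality for $1-f$ proves that $\mu$ is invariant.

\subsection{Proof of Lem.~\ref{LemReach}}\label{SecReachProof}

\begin{proof}
Put $\ell_*=R^{1/(d+4)}$ and $M=C_1\sqrt{\log R}$. By~\eqref{Tail}, we can choose $C_1$ so that the event
$$E_R=\{|\Xi_3|_{100R}\le M\}$$
has probability at least $1-R^{-1}$ for large $R$. The memory term in~\eqref{Dyn} is bounded together with its spatial derivatives, uniformly over trajectories.

On $E_R$, the acceleration is at most $2R$ during $[0,1]$ and at most $M+C$ during $[1,3]$. Thus $|q|\le2R$ on $[0,1]$, and
\begin{equation}\label{Range}
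\sup_{t\le3}|p(t)|\le4R,\qquad\sup_{t\le3}|q(t)|\le10R,\qquad|U_3(q(3)+\cdot\,)|_{40R}\le M+C<\log\ell_* .
\end{equation}

\medskip\noindent Part (1): By~\eqref{Range}, the state $Y_3$ is fast if $|p(3)|\ge\ell_*$. Otherwise it is $\sqrt R$-regular.

\medskip\noindent Part (2): We shift the noise so as to accelerate the particle when it is slow. If $|p(1)|>2\ell_*$, put $v=0$. Otherwise put
$$v(x,\tau)=-\frac{5\ell_*}{\bar g\int\rho}\,\big(x-q(1)\big)\cdot e_1\;1_{|x-q(1)|\le C_2\ell_*}\,1_{1<\tau\le2},$$
where $e_1$ is a fixed unit vector. The shift $v$ depends only on the noise in $0<\tau\le1$, and
$$\|v\|^2\le C\ell_*^{d+4}=CR .$$

Drive the particle with $\xi+v$, and suppose that $\xi\in E_R$. In the ball $|x-q(1)|\le C_2\ell_*-C$, a nonzero shift produces the spatially constant force
$$5\ell_*\,\bar g^{-1}e_1\int_1^2g(t-\tau)\,d\tau .$$
The size of this force is at most a constant times $\ell_*$, with a constant independent of $C_2$. For large $C_2$, the particle therefore stays in the ball during $[1,3]$. The total impulse of the force is $5\ell_*e_1$. In both cases we obtain
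$$|p(3)|\ge2\ell_*-2(M+C)\ge\ell_* .$$
The shift is supported in $\tau\le2$, so it makes no direct contribution to $U_3$. Hence~\eqref{Range} still holds, and $Z_3$ is fast.

Within distance one of this trajectory, the force has Lipschitz constant at most $CR$. Let $Z'$ be driven by the same shifted noise. Gronwall's inequality gives
$$\sup_{t\le3}\big(|q(t)-q'(t)|+|p(t)-p'(t)|\big)\le e^{CR}\epsilon ,$$
provided that $\epsilon$ is small enough for the right side to be less than one. The difference $U_3-U_3'$ comes only from the memory term. It is bounded, together with its derivatives, by $C\sup_{t\le3}|q(t)-q'(t)|$.

Let $B$ be the set of noises for which the three conclusions of Part (2) hold. We have shown that $\Prob[\xi+v\in B]\ge\frac12$. Apply the Cameron--Martin formula conditionally on the noise in $0<\tau\le1$. It shows that the law of $\xi+v$ has a density with respect to the law of $\xi$, and that the second moment of this density is at most $e^{CR}$. The Cauchy--Schwarz inequality now gives $\Prob[\xi\in B]\ge\frac14e^{-CR}$.
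\end{proof}

\begin{thebibliography}{99}

\bibitem{ALPW} C. Andrieu, A. Lee, S. Power, A.~Q. Wang, Explicit convergence bounds for Metropolis Markov chains: isoperimetry, spectral gaps and profiles, Ann. Appl. Probab. \textbf{34} (2024).

\bibitem{AN} K.~B. Athreya, P. Ney, A new approach to the limit theory of recurrent Markov chains, Trans. Amer. Math. Soc. \textbf{245} (1978).

\bibitem{Bismut} J.-M. Bismut, \emph{Large Deviations and the Malliavin Calculus}, Birkh\"auser, 1984.

\bibitem{Bogachev} V.~I. Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.

\bibitem{BdB} L. Bruneau, S. De Bi\`evre, A Hamiltonian model for linear friction in a homogeneous medium, Comm. Math. Phys. \textbf{229} (2002).

\bibitem{BS} L.~A. Bunimovich, Ya.~G. Sinai, Statistical properties of Lorentz gas with periodic configuration of scatterers, Comm. Math. Phys. \textbf{78} (1981).

\bibitem{CD} J.~T. Clark, L. Dubois, A Brownian particle in a microscopic periodic potential, arXiv preprint (2011).

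\bibitem{DGV} S. De Bi\`evre, T. Goudon, A. Vavasseur, Particles interacting with a vibrating medium: existence of solutions and convergence to the Vlasov--Poisson system, SIAM J. Math. Anal. \textbf{48} (2016).

\bibitem{DP} S. De Bi\`evre, P.~E. Parris, Equilibration, generalized equipartition, and diffusion in dynamical Lorentz gases, J. Stat. Phys. \textbf{142} (2011).

\bibitem{DFP} W. De Roeck, J. Fr\"ohlich, A. Pizzo, Quantum Brownian motion in a simple model system, Comm. Math. Phys. \textbf{293} (2010).

\bibitem{DK} W. De Roeck, A. Kupiainen, Diffusion for a quantum particle coupled to phonons in $d\ge3$, Comm. Math. Phys. \textbf{323} (2013).

\bibitem{DGL} D. D\"urr, S. Goldstein, J.~L. Lebowitz, A mechanical model of Brownian motion, Comm. Math. Phys. \textbf{78} (1981).

\bibitem{FKM} G.~W. Ford, M. Kac, P. Mazur, Statistical mechanics of assemblies of coupled oscillators, J. Math. Phys. \textbf{6} (1965).

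\bibitem{HM} M. Hairer, J.~C. Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, Ann. of Math. \textbf{164} (2006).

\bibitem{Holley} R. Holley, The motion of a heavy particle in an infinite one dimensional gas of hard spheres, Z. Wahrsch. Verw. Gebiete \textbf{17} (1971).

\bibitem{JP} V. Jak\v si\'c, C.-A. Pillet, Ergodic properties of classical dissipative systems I, Acta Math. \textbf{181} (1998).

\bibitem{LPD} P. Lafitte, P.~E. Parris, S. De Bi\`evre, Normal transport properties in a metastable stationary state for a classical particle coupled to a non-Ohmic bath, J. Stat. Phys. \textbf{132} (2008).

\bibitem{LS} L. Lov\'asz, M. Simonovits, Random walks in a convex body and an improved volume algorithm, Random Structures Algorithms \textbf{4} (1993).

\bibitem{MT} S. Meyn, R.~L. Tweedie, \emph{Markov Chains and Stochastic Stability}, 2nd ed., Cambridge University Press, 2009.

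\bibitem{Nualart} D. Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.

\bibitem{Nummelin} E. Nummelin, A splitting technique for Harris recurrent Markov chains, Z. Wahrsch. Verw. Gebiete \textbf{43} (1978).

\bibitem{RW} M. R\"ockner, F.-Y. Wang, Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups, J. Funct. Anal. \textbf{185} (2001).

\bibitem{Yokoyama} R. Yokoyama, Moment bounds for stationary mixing sequences, Z. Wahrsch. Verw. Gebiete \textbf{52} (1980).

\end{thebibliography}

\end{document}
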